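\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\R}{\mathbb R}

\title{Alexandrov's theorem for radial log-convex densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed connected embedded hypersurface of constant weighted mean curvature in Euclidean space, hyperbolic space or a hemisphere with a smooth radial log-convex density is a geodesic sphere. It is centered at the origin unless it lies in a centered ball on which the density is constant. This settles a conjecture of Johne and Silini, and removes the third-order conditions on the density required in these spaces by them and by Bai and Xia. The theorem extends to a class of warped products with nonincreasing radial curvature. In $\R^{m+1}$, $m\ge2$, we show that log-convexity is also necessary.
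\end{abstract}

\maketitle

\section{Introduction}

Round spheres are the only closed connected embedded hypersurfaces of constant mean curvature in Euclidean space. Alexandrov \cite{Al} proved this by reflection. Reilly \cite{Re} and Ros \cite{Ro} found integral proofs, and Brendle \cite{Br13} extended the theorem to substatic warped products by means of a Heintze--Karcher inequality.

The same problem arises when volume and area in a manifold $(M^{m+1},\bar g)$ are weighted by a density $e^{-\phi}$. Suppose that $\phi=\phi(r)$ is a smooth function on $M$ depending only on the distance $r$ from an origin $o$. The density is \emph{log-convex} if $\phi''\le0$. In Euclidean space this condition is equivalent to the stability of all centered spheres \cite{RCBM}. Chambers \cite{Ch} proved Brakke's conjecture that it makes centered balls isoperimetric, and Silini \cite{Si} obtained the hyperbolic analogue for strictly log-convex densities.

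These results concern minimizers. The critical points of the weighted isoperimetric problem are the hypersurfaces on which
\[
H_\phi=H-\inner{\bn\phi}{\nu}
\]
is constant, where $\nu$ is the outward unit normal and $H$ is the sum of the principal curvatures. We call them $\phi$-CMC hypersurfaces. For $\phi=-|x|^2/4$ they are the $\lambda$-self-expanders. Bai and Xia \cite{BX} and, independently, Johne and Silini \cite{JS} showed that closed embedded $\lambda$-self-expanders are centered spheres. See \cite{BX2} for another proof and \cite{Qi} for an immersed counterexample.

Both \cite{BX} and \cite{JS} adapt Brendle's argument, and both treat further radial densities subject to a differential inequality of third order in $\phi$. In space forms these inequalities are strictly stronger than log-convexity (Appendix \ref{app}). They exclude, for example, $e^{\sqrt{1+r^2}}$ on $\R^{m+1}$ and $\cosh r$ on $\mathbb H^{m+1}$. Johne and Silini \cite[Section 1]{JS} raised the conjecture that log-convexity alone suffices in Euclidean and hyperbolic space. Our main result proves it.

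\begin{theorem}\label{thm:main}
Let $M$ be $\R^{m+1}$, $\mathbb H^{m+1}$ or the open hemisphere centered at $o$, with $m\ge1$, and let $e^{-\phi}$ be a smooth radial log-convex density. Then every smooth closed connected embedded $\phi$-CMC hypersurface in $M$ is a geodesic sphere. It is either centered at $o$ or contained in a closed centered ball on which $\phi$ is constant.
\end{theorem}

The second alternative occurs exactly when $\phi$ is constant near $o$. It is also present in Chambers' theorem.

We deduce Theorem \ref{thm:main} from a result for warped products
\[
(M^{m+1},\bar g)=\bigl([0,\bar r)\times\mathbb S^m,\ dr^2+\lambda(r)^2g_{\mathbb S^m}\bigr),\qquad 0<\bar r\le\infty,
\]
which close up smoothly at $o=\{r=0\}$ and carry a smooth radial density $e^{-\phi}$. The hypotheses are as follows.
\begin{itemize}
\item[(A1)] $\lambda'>0$ on $[0,\bar r)$.
\item[(A2)] The radial curvature $K=-\lambda''/\lambda$ is nonincreasing.
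\item[(A3)] $M$ has no conjugate points.
\item[(A4)] $\phi''\le0$.
\end{itemize}
Conditions (A1) and (A3) hold automatically if $K\le0$.

\begin{theorem}\label{thm:warped}
Assume (A1)--(A4), and let $\Sigma\subset M$ be a smooth closed connected embedded $\phi$-CMC hypersurface. Then at least one of the following holds:
\begin{enumerate}
\item $\Sigma$ is a geodesic sphere centered at $o$;
\item $\Sigma$ bounds a geodesic ball of constant sectional curvature, and $\phi$ is constant on the smallest centered ball containing $\Sigma$.
\end{enumerate}
\end{theorem}

All the spheres listed are $\phi$-CMC, so this is a complete classification. In Euclidean space the hypothesis on the density cannot be weakened at all.

\begin{theorem}\label{thm:converse}
Let $m\ge2$, and let $e^{-\phi}$ be a smooth radial density on $\R^{m+1}$ which is not log-convex. Then there is a smooth embedded $\phi$-CMC hypersurface, diffeomorphic to $\mathbb S^m$, which is neither a centered sphere nor contained in a centered ball on which $\phi$ is constant.
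\end{theorem}

Thus in $\R^{m+1}$, $m\ge2$, the conclusion of Theorem \ref{thm:main} holds if and only if the density is log-convex. Nonround examples for the Gaussian density were already known; see \cite{CLW} and the references there.

Outside space forms, Theorem \ref{thm:warped} complements the theorem of \cite{BX} and does not contain it: that theorem also allows other fibers and a boundary, under a condition coupling $\lambda$ and $\phi$. For constant $\phi$, Brendle's theorem needs less than (A2) and (A3). We do not know whether his substatic condition suffices for every log-convex density.

Our proof uses a two-point maximum principle in place of a Heintze--Karcher inequality. In Euclidean space the idea is short. Let $\Sigma=\partial\Omega$, and maximize
\[
T(x,z)=\frac{|x|^2-|z|^2}{2|x-z|}\qquad\text{over }x\in\overline\Omega,\ z\notin\Omega .
\]
This is the signed distance from the origin to the hyperplane bisecting $x$ and $z$. Let $p$ be the point of that hyperplane closest to the origin. At a positive maximum, reflection gives $H(x)\ge H(z)$. Since the direction of the hyperplane is free to vary, we also learn that the normals at $x$ and $z$ both point directly away from $p$. This forces $\inner{\partial_r}{\nu(x)}\ge|\inner{\partial_r}{\nu(z)}|$, and log-convexity then gives $H(x)\le H(z)$. It remains to show that the supremum is attained and to analyze the equality.

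Several ingredients have precedents. Reflection in all directions at once was used for curvature flows by Chow and Gulliver \cite{CG}. Two-point maximum principles on embedded hypersurfaces appear in the work of Andrews \cite{An} and Brendle \cite{BrL}, and the latter also uses Bony's principle \cite{Bo} in the equality case. Our comparison of index forms is similar to the mirror coupling of Kendall \cite{Ke}. The comparison of two points through circles centered on an axis has a counterpart in Chambers' analysis of the profile curve of a minimizer \cite{Ch}.

Section \ref{sec:2} constructs the function $T$ on warped products. Section \ref{sec:3} derives a differential inequality for $T$ and studies its maximum. The three theorems are proved in Section \ref{sec:4}. Appendix \ref{app} compares log-convexity with the conditions of \cite{BX,JS}.

\section{Warped product manifolds with radial density}\label{sec:2}

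In this section and the next we assume (A1)--(A4). We write $B_t=\{r<t\}$ and $f=-\phi'$. Smoothness gives $f(0)=0$, so $f$ is nonnegative and nondecreasing.

The function $L=\int_0^r\lambda$ satisfies $\bn^2L=\lambda'\bar g>0$. Hence each closed centered ball has strictly convex boundary and traps no geodesic. By (A3) it is a simple manifold; see \cite[Section 3.8]{PSU}. Consequently any two points of $M$ are joined by a unique geodesic, this geodesic is minimizing, and $\exp_q$ is a diffeomorphism from its domain onto $M$. The functions
\[
Q(x,q)=\tfrac12d(x,q)^2,\qquad G(x,z,q)=Q(x,q)-Q(z,q)
\]
are smooth, and $\bn_qQ=-\exp_q^{-1}x$.

Let $p\ne o$. For $v\in T_pM$ put $\bar v=v-2\inner{v}{\partial_r}\partial_r$, and call $v$ \emph{outward} if $\inner v{\partial_r}>0$. For an outward vector $v$ in the domain of $\exp_p$ and $0\le s\le1$, set
\begin{gather*}
\gamma(s)=\exp_p(sv),\qquad \bar\gamma(s)=\exp_p(s\bar v),\qquad x=\gamma(1),\qquad z=\bar\gamma(1),\\
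\rho=|v|,\qquad a=|v-\bar v|\le 2\rho,\qquad n_x=\gamma'(1)/\rho,\qquad n_z=\bar\gamma'(1)/\rho .
\end{gather*}
Let $I_s:T_{\gamma(s)}M\to T_{\bar\gamma(s)}M$ be the isometry obtained by parallel transport to $p$, reflection $w\mapsto\bar w$, and parallel transport along $\bar\gamma$. We write $I=I_1$, so that $In_x=n_z$. Finally, let $\mathcal R_\gamma(Y)=\inner{R(Y,\gamma')\gamma'}{Y}$ and
\[
E=\inner{\bn\phi(z)}{n_z}-\inner{\bn\phi(x)}{n_x}.
\]

\begin{lemma}\label{lem:mirror}
The geodesic $\bar\gamma$ is defined on $[0,1]$, and the following hold.
\begin{enumerate}
\item $r(\bar\gamma(s))<r(\gamma(s))$ for $0<s\le1$.
\item $\mathcal R_\gamma(Y)\le\mathcal R_{\bar\gamma}(I_sY)$ for all $Y\in T_{\gamma(s)}M$.
\item $E\ge0$. If $E=0$ and $v$ is not radial, then $\phi$ is constant on $B_{r(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\gamma$ backwards. By the convexity of $L$, the function $r\circ\gamma$ has a minimum at some $s=-s_0<0$. By symmetry it is a function of $|s+s_0|$, and this function is strictly increasing. An isometry fixing $o$ and $p$ takes $\bar v$ to $-v$, so $r(\bar\gamma(s))=r(\gamma(-s))$. Since $|s_0-s|<s_0+s$ for $s>0$, we obtain the existence of $\bar\gamma$ and (1).

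By Clairaut's relation, $\lambda(r)$ times the sine of the angle with $\partial_r$ has the same constant value $\ell$ along both geodesics. Hence (1) and (A1) give, for $z\neq o$,
\begin{equation}\label{eq:clairaut}
\inner{\partial_r}{n_x}=\sqrt{1-\frac{\ell^2}{\lambda(r(x))^2}}\ \ge\ \sqrt{1-\frac{\ell^2}{\lambda(r(z))^2}}=|\inner{\partial_r}{n_z}|,
\end{equation}
with strict inequality if $\ell>0$. Therefore
\[
E\ge f(r(x))\bigl(\inner{\partial_r}{n_x}-|\inner{\partial_r}{n_z}|\bigr)\ge0 .
\]
If $z=o$, then $\ell=0$ and $E=f(r(x))\ge0$. This proves (3).

Both geodesics lie in a totally geodesic plane $P$ through $o$. Along either one, the Jacobi operator is diagonal with respect to the parallel splitting into the tangent line, the normal line in $P$, and $(TP)^\perp$. The maps $I_s$ preserve this splitting. The three eigenvalues are $0$, $\rho^2K(r)$ and $\rho^2K_\ell(r)$, where
\[
K_\ell=K+\frac{\ell^2\chi}{\lambda^4},\qquad \chi=1-(\lambda')^2+\lambda\lambda''.
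\]
We have $\chi(0)=0$ and $\chi'=-\lambda^2K'\ge0$. Thus, wherever $\lambda\ge\ell$,
\begin{equation}\label{eq:Kl}
K_\ell'=\Bigl(1-\frac{\ell^2}{\lambda^2}\Bigr)K'-\frac{4\ell^2\lambda'\chi}{\lambda^5}\le0 .
\end{equation}
Now (2) follows from (1).
\end{proof}

Denote by $\mathcal Q(\xi,\zeta,w)$ the Hessian of $G$ on $M\times M\times M$ at $(x,z,p)$, viewed as a quadratic form in the tangent vector $(\xi,\zeta,w)$.

\begin{lemma}\label{lem:index}
If $\xi\in T_xM$ and $w\in T_pM$ is orthogonal to $\partial_r$, then $\mathcal Q(\xi,I\xi,w)\ge0$. If $\mathcal Q(\xi,I\xi,0)=0$ for all $\xi$ in a basis of $n_x^\perp$, then equality holds identically in Lemma \ref{lem:mirror}(2).
\end{lemma}

\begin{proof}
Let $J$ be the Jacobi field along $\gamma$ with $J(0)=w$ and $J(1)=\xi$. The Hessian of $Q$ at $(x,p)$ in the direction $(\xi,w)$ equals $\int_0^1(|J'|^2-\mathcal R_\gamma(J))\,ds$. Since $\bar w=w$, the field $I_sJ$ along $\bar\gamma$ has boundary values $w$ and $I\xi$. By the index lemma, its index form is an upper bound for the Hessian of $Q$ at $(z,p)$ in the direction $(I\xi,w)$. Hence
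\[
\mathcal Q(\xi,I\xi,w)\ge\int_0^1\bigl(\mathcal R_{\bar\gamma}(I_sJ)-\mathcal R_\gamma(J)\bigr)\,ds\ge0 .
\]
When $w=0$ and $\xi$ runs through a basis of $n_x^\perp$, the vectors $J(s)$ form a basis of $\gamma'(s)^\perp$ for each $s>0$. A nonnegative quadratic form that vanishes on a basis is zero, and the last assertion follows.
\end{proof}

Next we show that every pair in $U=\{(x,z)\in M\times M:r(x)>r(z)\}$ arises from this construction.

\begin{proposition}\label{prop:T}
For each $(x,z)\in U$ there are a unique point $p\ne o$ and a unique outward $v\in T_pM$ such that $x=\exp_pv$ and $z=\exp_p\bar v$. They depend smoothly on $(x,z)$. The function
\[
T(x,z):=r(p)
\]
satisfies $0<T<r(x)$, and $G(x,z,\cdot)$ is positive on $B_T$ and vanishes at $p$.
\end{proposition}

\begin{proof}
\emph{Existence.} The function $G(x,z,\cdot)$ is positive at $o$ and negative at $x$. Its gradient $\exp_q^{-1}z-\exp_q^{-1}x$ never vanishes. Let $p$ be a zero closest to $o$. Then $0<r(p)<r(x)$, and the gradient at $p$ equals $-a\partial_r$ for some $a>0$. The vectors $v=\exp_p^{-1}x$ and $\exp_p^{-1}z=v-a\partial_r$ have the same length. So $v$ is outward and $\exp_p^{-1}z=\bar v$.

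\emph{Uniqueness.} Let $(p,v)$ be any solution. It suffices to prove that $G(x,z,q)>0$ for all $q\ne p$ with $r(q)\le r(p)$. Define a folding map $\Phi:M\to M$ by $\Phi(\exp_pw)=\exp_p\bar w$ if $w$ is outward, and $\Phi(\exp_pw)=\exp_pw$ otherwise. It is continuous and piecewise smooth. By (A3), Lemma \ref{lem:mirror}(2) and Sturm comparison in each summand of the splitting above, $|d\Phi|\le1$. Thus $\Phi$ does not increase lengths.

The strict convexity of $L$ gives $\inner{\exp_p^{-1}q}{\partial_r}<0$, so $\Phi$ is the identity near $q$. Let $\alpha$ be the geodesic from $q$ to $x$. Then $\Phi\circ\alpha$ joins $q$ to $z$, and so $d(q,z)\le d(q,x)$. If equality held, $\Phi\circ\alpha$ would be a minimizing curve of the same length as $\alpha$, agreeing with $\alpha$ near $q$. This would force $z=x$. Hence $G(x,z,q)>0$.

\emph{Smoothness.} The point $p$ is determined by the conditions that $G=0$, that $\partial_rG<0$, and that the derivative of $G(x,z,\cdot)$ along the centered sphere through $p$ vanishes. The Hessian of the restriction to that sphere is $\mathcal Q(0,0,w)+a\frac{\lambda'}{\lambda}|w|^2$, which is positive definite by Lemma \ref{lem:index}. The implicit function theorem applies.
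\end{proof}

From now on $p,v,\rho,a,n_x,n_z,I,E$ are regarded as functions on $U$.

\begin{lemma}\label{lem:deriv}
We have
\begin{equation}\label{eq:first}
a\,\bn_xT=\rho\,n_x,\qquad a\,\bn_zT=-\rho\,n_z .
\end{equation}
Along a curve in $U$, write $\dot p=w+\dot T\partial_r$ with $w\perp\partial_r$, and let $\ddot x,\ddot z$ denote covariant accelerations. Then
\begin{equation}\label{eq:second}
a\ddot T=\mathcal Q(\dot x,\dot z,\dot p)+a\frac{\lambda'(T)}{\lambda(T)}|w|^2+\rho\inner{n_x}{\ddot x}-\rho\inner{n_z}{\ddot z}.
\end{equation}
\end{lemma}

\begin{proof}
The gradient of $G$ at $(x,z,p)$ is $(\rho n_x,-\rho n_z,-a\partial_r)$. Differentiate the identity $G(x,z,p)=0$ once and twice, and use $\ddot T=\inner{\partial_r}{\ddot p}+\frac{\lambda'}{\lambda}|w|^2$.
\end{proof}

\section{A two-point maximum principle}\label{sec:3}

Let $\Sigma$ be as in Theorem \ref{thm:warped}, let $\Omega$ be the relatively compact domain that it bounds, and fix $R<\bar r$ with $\overline\Omega\subset B_R$. The letter $C$ denotes positive constants depending only on $\bar g$, $\phi$, $\Sigma$ and $R$, unless stated otherwise. We put $\sigma=d(x,z)$. For pairs in $U$ with $r(x)\le R$ we have $C^{-1}\sigma\le a\le C\sigma$, because the maps $\exp_p^{-1}$ are uniformly bi-Lipschitz on $\overline B_R$.

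For $(x,z)\in U\cap(\Sigma\times\Sigma)$ define
\[
\delta=|\nu(x)-n_x|+|\nu(z)-n_z| .
\]
Suppose that $\delta\le\frac12$, and let $e_1,\dots,e_m$ be an orthonormal basis of $T_x\Sigma$. Project the vectors $Ie_i$ to $T_z\Sigma$ and apply the Gram--Schmidt process. Since $|I\nu(x)-\nu(z)|\le\delta$, this gives an orthonormal basis $\tilde e_i$ with $|\tilde e_i-Ie_i|\le C\delta$. Put $W_i=(e_i,\tilde e_i)$. For a function $u$ on $\Sigma\times\Sigma$, with $\nabla$ the product connection, write
\[
\dot u_i=W_i(u),\qquad \mathcal Lu=\sum_{i=1}^m\nabla^2u(W_i,W_i).
\]
Also write $dp(W_i)=w_i+\dot T_i\partial_r$ with $w_i\perp\partial_r$, and
\[
b_i=\inner{D_xe_i-D_z\tilde e_i}{\partial_r},
\]
where $D_x$ and $D_z$ are the differentials of $\exp_p^{-1}$ at $x$ and $z$, with $p$ held fixed.

\begin{proposition}\label{prop:key}
At every such pair,
\begin{equation}\label{eq:key}
a\mathcal LT\ge \rho E+\sum_i\Bigl(\mathcal Q(e_i,Ie_i,w_i)+\frac aC|w_i|^2\Bigr)-2\sum_ib_i\dot T_i-C\Bigl(\delta+\frac{\delta^2}{a}\Bigr).
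\end{equation}
Each of the terms $\rho E$ and $\mathcal Q(e_i,Ie_i,w_i)$ is nonnegative.
\end{proposition}

\begin{proof}
Apply \eqref{eq:second} to the geodesic of $\Sigma\times\Sigma$ with velocity $W_i$, and sum over $i$. Since $H_\phi$ is constant, the acceleration terms add up to
\[
-\rho H(x)\inner{n_x}{\nu(x)}+\rho H(z)\inner{n_z}{\nu(z)}\ge\rho\bigl(H(z)-H(x)\bigr)-C\delta\ge\rho E-C\delta .
\]
For the remaining terms we use
\[
\mathcal Q(\xi,\zeta,w)=\bn^2Q(\cdot,p)(\xi,\xi)-\bn^2Q(\cdot,p)(\zeta,\zeta)-2\inner{D_x\xi-D_z\zeta}{w}+\bn_q^2G(w,w).
\]
Here $|\bn_q^2G|\le C\sigma\le Ca$. Moreover, $a|\dot T_i|\le C\delta$ by \eqref{eq:first}. It follows that
\[
\mathcal Q(e_i,\tilde e_i,w_i+\dot T_i\partial_r)\ge\mathcal Q(e_i,Ie_i,w_i)-2b_i\dot T_i-C\Bigl(\delta+\delta|w_i|+\frac{\delta^2}a\Bigr).
\]
Since $\lambda'/\lambda$ has a positive lower bound on $(0,R]$, Young's inequality absorbs $C\delta|w_i|$ into half of $a\frac{\lambda'}\lambda|w_i|^2$, at the cost of $C\delta^2/a$. This proves \eqref{eq:key}. The signs come from Lemmas \ref{lem:mirror} and \ref{lem:index}.
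\end{proof}

Now set
\[
\mathcal P=\{(x,z)\in U:x\in\overline\Omega,\ z\notin\Omega\},\qquad t_*=\sup_{\mathcal P}T .
\]
For the rest of this section we assume that $\mathcal P\neq\emptyset$, so that $0<t_*\le R$.

\begin{lemma}\label{lem:attained}
The supremum $t_*$ is attained.
\end{lemma}

\begin{proof}
A sequence in $\mathcal P$ along which $T$ and $\sigma$ are bounded away from zero has a subsequence converging in $\mathcal P$. Indeed, $(p,v)$ subconverges to a limit with $p\ne o$ and $v$ outward, and Lemma \ref{lem:mirror}(1) applies. Suppose that $t_*$ is not attained. Then $\sigma\to0$ along every maximizing sequence. We shall reach a contradiction by maximizing $T+\eta\sigma$ for small $\eta>0$.

\smallskip
\emph{Step 1: $\sup_{\mathcal P}(T+\eta\sigma)>t_*$ for every $\eta>0$.}
Take a maximizing sequence $(x_k,z_k)$ for $T$. We may assume that $x_k,z_k\to x_0\in\Sigma$ and that the directions from $z_k$ to $x_k$ converge to a unit vector $e$. Then $\inner{e}{\nu(x_0)}\le0$, and
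\[
\frac{G(x_k,z_k,q)}{d(x_k,z_k)}\longrightarrow\Gamma(q):=\inner{\bn_xQ(x_0,q)}{e}.
\]
By Proposition \ref{prop:T}, $\Gamma\ge0$ on $\overline B_{t_*}$. The gradient $\bn\Gamma=-d(\exp_q^{-1})_{x_0}e$ has length at least $C^{-1}$ there. Following $-\bn\Gamma$ from $q$ for a length $t_*-r(q)$, we find that $\Gamma(q)\ge C^{-1}(t_*-r(q))$ on $\overline B_{t_*}$.

Choose a smooth curve $\alpha$ with $\alpha(0)=x_0$ and $\alpha'(0)=e$, lying in $\Sigma$ if $e$ is tangent to $\Sigma$. For small $s>0$ we have $\alpha(s)\in\overline\Omega$ and $\alpha(-s)\notin\Omega$. Uniformly for $q\in\overline B_{t_*}$,
\[
G(\alpha(s),\alpha(-s),q)=2s\Gamma(q)+O(s^3).
\]
This is positive for $r(q)\le t_*-C's^2$, with $C'$ independent of $s$, and in particular at $q=o$. Hence $(\alpha(s),\alpha(-s))$ belongs to $\mathcal P$ and satisfies $T\ge t_*-C's^2$ and $\sigma\ge s$. This proves the claim.

\smallskip
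By Step 1 and the compactness noted above, for small $\eta$ the function $T+\eta\sigma$ attains its maximum over $\mathcal P$ at some pair $(x,z)$ depending on $\eta$. As $\eta\to0$ we have $T(x,z)\to t_*$. Hence $\sigma\to0$ and $a\to0$.

\smallskip
\emph{Step 2: first-order conditions.}
Let $\omega$ be the unit tangent field of the geodesic from $z$ to $x$. By \eqref{eq:first} and $a\le2\rho$, the gradients of $T+\eta\sigma$ in $x$ and in $z$ are nonzero for $\eta<\frac12$. So $x,z\in\Sigma$, and
\begin{equation}\label{eq:lagrange}
\rho n_x+\eta a\,\omega_x=\mu_x\nu(x),\qquad \rho n_z+\eta a\,\omega_z=\mu_z\nu(z),\qquad 0<\mu_x,\mu_z\le2\rho .
\end{equation}
Pair these equations with $\omega_x$ and $\omega_z$, respectively, and subtract. Since $\Sigma$ is compact and embedded, $|\inner\nu\omega|\le C\sigma$ at both ends. We obtain
\[
\int_0^\sigma\bn^2Q(\cdot,p)(\omega,\omega)=\rho\inner{n_x}{\omega_x}-\rho\inner{n_z}{\omega_z}\le C\rho\sigma .
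\]
If $\rho$ is small, the left side is at least $\sigma/2$. Therefore $\rho\ge C^{-1}$, and \eqref{eq:lagrange} gives $\delta\le C\eta a$.

\smallskip
\emph{Step 3: second-order conditions.}
At the maximum, $\dot T_i=-\eta\dot\sigma_i$ and $\mathcal LT\le-\eta\mathcal L\sigma$. The second variation formula for the length of a short geodesic gives $\mathcal L\sigma\ge-C$. Inserting these facts into \eqref{eq:key} and dividing by $\eta$, we get
\begin{equation}\label{eq:contra}
\sum_ib_i\dot\sigma_i\le Ca\longrightarrow0 .
\end{equation}

We now compute the limit of the left side. Along a subsequence, $p\to p_0\neq o$, $v\to v_0\ne0$, the points $x$ and $z$ both tend to $x_1=\exp_{p_0}v_0$, and the bases $e_i$ converge. Since $a\to0$, we have $v_0\perp\partial_r$. Let $\tau\in T_{x_1}M$ be the parallel transport of $\partial_r$ along $s\mapsto\exp_{p_0}(sv_0)$. As $\delta\to0$, this geodesic is normal to $\Sigma$ at $x_1$. Thus $\tau$ is a unit tangent vector of $\Sigma$.

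The maps $I$ converge to the reflection in $\tau^\perp$, so the limit of $e_i$ minus the limit of $\tilde e_i$ is $2\inner{e_i}\tau\tau$. The splitting of the Jacobi operator and (A3) give
\[
d(\exp_{p_0})_{v_0}\partial_r=j\tau\qquad\text{with }j>0.
\]
Since $v-\bar v=a\partial_r$, it follows that $\omega\to\tau$. Consequently
\[
\dot\sigma_i\to2\inner{e_i}\tau,\qquad b_i\to\frac2j\inner{e_i}\tau,\qquad \sum_ib_i\dot\sigma_i\to\frac4j>0 .
\]
This contradicts \eqref{eq:contra}.
\end{proof}

We use Bony's strong maximum principle \cite{Bo} in the following form; see \cite[Corollary 9.7]{Br10}. \emph{Let $W_1,\dots,W_m$ be smooth vector fields on a Riemannian manifold, and let $u\ge0$ be a smooth function with $\sum_i\nabla^2u(W_i,W_i)\le C|\nabla u|$. If a smooth path with velocity $\sum_ic_i(s)W_i$, where the $c_i$ are smooth, starts in $\{u=0\}$, then it remains in $\{u=0\}$.}

\begin{lemma}\label{lem:sphere}
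$\Sigma$ is a geodesic sphere whose center $p$ satisfies $r(p)=t_*$. If $\rho$ is its radius, then for every outward $v\in T_pM$ of length $\rho$ we have $E=0$, and equality holds identically in Lemma \ref{lem:mirror}(2).
\end{lemma}

\begin{proof}
Let $\mathcal M=\{(x,z)\in\mathcal P:T=t_*\}$, which is nonempty by Lemma \ref{lem:attained}. By \eqref{eq:first}, every pair in $\mathcal M$ lies in $\Sigma\times\Sigma$ and has $\delta=0$. At such a pair $\dot T_i=0$ and $\mathcal LT\le0$. Hence \eqref{eq:key} gives
\begin{equation}\label{eq:rigid}
E=0,\qquad dp(W_i)=0,\qquad \mathcal Q(e_i,Ie_i,0)=0\qquad\text{on }\mathcal M .
\end{equation}

Fix $(x_0,z_0)\in\mathcal M$ and a smooth orthonormal frame $e_i$ of $\Sigma$ near $x_0$. On a small neighborhood of $(x_0,z_0)$ in $\Sigma\times\Sigma$, the $W_i$ are smooth vector fields, and $a$ and $\rho$ are bounded away from zero. By \eqref{eq:first}, we have $\delta\le C|\nabla T|$ there, where $C$ may now depend on the neighborhood. So \eqref{eq:key} shows that $u=t_*-T\ge0$ satisfies $\mathcal Lu\le C|\nabla u|$.

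Every short path in $\Sigma$ starting at $x_0$ lifts to a path starting at $(x_0,z_0)$ and tangent to the span of the $W_i$. By Bony's principle the lift stays in $\mathcal M$. By \eqref{eq:rigid}, $p$ is constant along it. So is $\rho=d(x,p)$, because $n_x=\nu(x)$. Thus a neighborhood of $x_0$ in $\Sigma$ is an open piece of the geodesic sphere with center $p$ and radius $\rho$, and each point $\exp_pv$ of this piece satisfies $(\exp_pv,\exp_p\bar v)\in\mathcal M$.

Keep these values of $p$ and $\rho$ fixed, and consider the set of outward vectors $v$ of length $\rho$ for which $(\exp_pv,\exp_p\bar v)$ is defined and belongs to $\mathcal M$. The preceding argument, applied at each of its points, shows that it is open in the open hemisphere of outward vectors of length $\rho$. It is also closed there, since $\exp_p^{-1}\Sigma$ is compact. Hence it is the whole hemisphere.

It follows that $\Sigma$ contains the entire geodesic sphere. Being connected, $\Sigma$ equals this sphere. The remaining assertions follow from \eqref{eq:rigid} and Lemma \ref{lem:index}.
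\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:converse}}\label{sec:4}

\begin{proof}[Proof of Theorem \ref{thm:warped}]
If $\mathcal P$ is empty, then $r(x)\le r(z)$ for all $x,z\in\Sigma$. So $r$ is constant on $\Sigma$, and (1) holds.

Otherwise Lemma \ref{lem:sphere} applies, and the smallest centered ball containing $\Sigma$ has radius $t_*+\rho$. Apply Lemma \ref{lem:mirror}(3) to nonradial vectors $v$ tending to $\rho\,\partial_r$. This shows that $\phi$ is constant on that ball.

For $v=\rho\,\partial_r$, the equality in Lemma \ref{lem:mirror}(2) gives $K(t_*+s)=K(|t_*-s|)$ for $0\le s\le\rho$. Since $K$ is monotone, it is constant on $[\max\{0,t_*-\rho\},\,t_*+\rho]$. This proves (2) when $m=1$.

If $m\ge2$ and $v$ is not radial, we also have $K_\ell(r(z))=K_\ell(r(x))$ with $\ell>0$. By \eqref{eq:Kl}, $\chi$ vanishes on $[r(z),r(x)]$, and hence on $[0,r(x)]$. Letting $v\to\rho\,\partial_r$, we find that $\chi=0$ and $K$ is constant on $[0,t_*+\rho]$. So $B_{t_*+\rho}$ has constant sectional curvature.
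\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The three spaces correspond to $\lambda=r$, $\lambda=\sinh r$, and $\lambda=\sin r$ with $r<\pi/2$. Each satisfies (A1)--(A3), so Theorem \ref{thm:warped} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
By assumption $\phi''>0$ somewhere. There are two cases.

\medskip
\noindent\textbf{Case 1: $\phi''$ changes sign.}
We use a Lyapunov--Schmidt reduction. By continuity there are $0<r_1<r_2$ such that $\phi''(r_1)\phi''(r_2)<0$ and $t^2\phi''(t)<m+2$ on $[r_1,r_2]$. For $t$ in this interval, consider radial graphs $r=t+w$, where $w\in C^{2,\alpha}(\mathbb S^m)$ is invariant under rotations about the last coordinate axis. The linearization of $H_\phi$ at $w=0$ is
\[
w\longmapsto-t^{-2}(\Delta_{\mathbb S^m}+m)w-\phi''(t)w .
\]
It acts on the last coordinate function $Y$ as multiplication by $-\phi''(t)$. On spherical harmonics of degree at least two, its eigenvalues are at least $(m+2)t^{-2}-\phi''(t)>0$.

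By the implicit function theorem, for small $\varepsilon$ there is a solution $w=\varepsilon Y+w_1$ of $H_\phi=c+\beta Y$, with $w_1$ orthogonal to $1$ and $Y$ and with $c,\beta$ constant. It depends smoothly on $(t,\varepsilon)$, and uniformly in $t\in[r_1,r_2]$,
\[
w_1=O(\varepsilon^2),\qquad \beta=-\varepsilon\phi''(t)+O(\varepsilon^2).
\]
For small $\varepsilon\ne0$, the number $\beta$ therefore vanishes at some $t\in(r_1,r_2)$. The corresponding graph is $\phi$-CMC, and it is smooth by elliptic regularity. It is not a centered sphere. It has points with $r>r_1$, and $\phi''(r_1)\ne0$, so it does not lie in a centered ball on which $\phi$ is constant.

\medskip
\noindent\textbf{Case 2: $\phi''\ge0$ everywhere.}
We construct a dumbbell by shooting. The function $g=\phi'$ is nonnegative and nondecreasing, and it vanishes exactly on an interval $[0,R_0]$ with $0\le R_0<\infty$. Choose a radius slightly larger than $R_0$, and rescale so that it becomes $2$. In this way we may assume that $\varepsilon:=g(2)$ is positive and as small as we please. Modify $g$ smoothly on $r>2$ so that $|g|\le2\varepsilon$ everywhere. This is harmless, because the hypersurface will lie in $\overline B_2$.

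Describe a hypersurface of revolution by its distance $u$ from the axis and its height $h$, as functions of arc length. The equation $H_\phi=m/\rho$ becomes
\begin{equation}\label{eq:ode}
u'=\cos\theta,\qquad h'=-\sin\theta,\qquad \theta'=\frac m\rho+g(r)y-(m-1)\frac{\sin\theta}u,
\end{equation}
where $y=\inner{\partial_r}\nu=(u\sin\theta+h\cos\theta)/r$. For $\rho\in[\frac12,\frac32]$, take the solution issuing from the axis at $(u,h,\theta)=(0,2,0)$. As usual, it exists by a contraction argument, depends continuously on $\rho$, and generates a smooth cap. The quantity $F=u^{m-1}\sin\theta-u^m/\rho$ satisfies
\begin{equation}\label{eq:flux}
F'=u^{m-1}g(r)\,y\,u',\qquad F(0)=0 .
\end{equation}

For $g=0$ the solution is the semicircle $u=\rho\sin\theta$, $h=2-\rho+\rho\cos\theta$. Let $y_+(u)$ and $y_-(u)$ be the values of $y$ on its upper and lower halves. By \eqref{eq:clairaut}, applied with $p$ the center of the circle, $y_+>|y_-|$ for $0<u<\rho$. So we can fix $\kappa<1$ and a small $\eta>0$, both depending only on $m$, such that for all $\rho\in[\frac12,\frac32]$
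\begin{equation}\label{eq:gap}
\eta^m+\int_0^\rho u^{m-1}|y_-|\,du<\kappa\int_0^\rho u^{m-1}y_+\,du .
\end{equation}
We take $\eta<1/(8m+4)$, and then take $\varepsilon$ small depending on $\eta$.

While $u$ increases, \eqref{eq:flux} gives $\sin\theta/u=1/\rho+O(\varepsilon)$. Together with continuous dependence away from the axis, this shows that $u,h,\theta,\theta'$ are uniformly close to their values on the semicircle, until $u$ has come back down to $\eta$. Call the initial part, where $0\le\theta\le\pi/2$, the \emph{upper arc}. On it $y>0$, and $r$ decreases because
\[
rr'=u\cos\theta-h\sin\theta=u\bigl(1-2/\rho+o(1)\bigr)\qquad\text{as }\varepsilon\to0.
\]
Call the maximal continuation on which $\pi/2<\theta<\pi$, $u>0$ and $h>0$ the \emph{lower arc}. On it $u$, $h$ and $r$ all decrease. In particular it has finite length.

Let $r_1$ and $F_1$ be the values of $r$ and $F$ where the two arcs meet. Since $g$ is monotone on $[0,2]$ and $g(2)>0$, equation \eqref{eq:flux} gives
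\[
F_1>0,\qquad F_1\ge g(r_1)\int_{\rm upper}u^{m-1}y\,du .
\]
The part of the lower arc with $u\le\eta$ contributes at most $\eta^m$ to $\int u^{m-1}|y|\,|du|$. Hence \eqref{eq:gap} yields, everywhere on the lower arc,
\[
u^{m-1}\sin\theta\ \ge\ F\ \ge\ F_1-g(r_1)\int_{\rm lower}u^{m-1}|y|\,|du|\ \ge\ (1-\kappa)F_1>0 .
\]
As $m\ge2$, both $u$ and $\sin\theta$ stay away from zero. So the lower arc ends at a regular point of \eqref{eq:ode} at which $h=0$ or $\theta=\pi/2$.

Both crossings are transversal. Indeed, $h'<0$ at the endpoint. Also, $\theta$ can return to $\pi/2$ only where $u<\eta$, and \eqref{eq:ode} gives
\begin{equation}\label{eq:neck}
\theta'\le2m+1-\frac1{2\eta}<-\frac1{4\eta}\qquad\text{if }u\le\eta\text{ and }\frac\pi2\le\theta\le\frac{5\pi}6 .
\end{equation}
Thus the following disjoint sets are open in $[\frac12,\frac32]$:
\begin{align*}
\mathcal A&=\{\rho:\text{the lower arc ends with }h=0,\ \theta>\pi/2\},\\
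\mathcal B&=\{\rho:\text{the lower arc ends with }h>0,\ \theta=\pi/2\}.
\end{align*}
Comparison with the semicircle shows that $\frac32\in\mathcal A$. For $\rho=\frac12$, the lower arc reaches $u=\eta$ at a height greater than $\frac34$. After that point, its part with $\theta\ge5\pi/6$ has length at most $2\eta$, because $u'\le-\frac12$ there. The rest has length at most $5\eta$, by \eqref{eq:neck}. Since $7\eta<\frac34$, we get $\frac12\in\mathcal B$.

By connectedness, some $\rho$ belongs to neither set. Its lower arc ends with both $h=0$ and $\theta=\pi/2$. The system \eqref{eq:ode} is invariant under $(s,h,\theta)\mapsto(-s,-h,\pi-\theta)$, so reflection in $\{h=0\}$ completes the profile smoothly. The height is strictly monotone along the profile. We obtain an embedded $\phi$-CMC sphere in $\overline B_2$. It has a neck, so it is not round, and it reaches $r=2$, where $\phi'>0$.
\end{proof}

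\appendix
\section{The earlier structural conditions in space forms}\label{app}

Let $\lambda$ be $r$, $\sinh r$ or $\sin r$, with $r<\pi/2$ in the last case, and put $f=-\phi'$. Bai and Xia \cite{BX} assume $f\ge0$ and $\mathcal C_{\lambda,\phi}\ge0$. In these spaces their quantity $\mathcal C_{\lambda,\phi}$, written out in their appendix, satisfies
\begin{equation}\label{eq:compare}
\mathcal C_{\lambda,\phi}+\lambda'f^2=\lambda^{-m}e^{\phi}\bigl(\lambda^{m+1}e^{-\phi}f'\bigr)'-\frac{1+m(\lambda')^2}{\lambda}\,f .
\end{equation}
In Euclidean and hyperbolic space, Johne and Silini \cite{JS} assume $f\ge0$ and an inequality equivalent to the nonnegativity of \eqref{eq:compare}.

Under either hypothesis, $\lambda^{m+1}e^{-\phi}f'$ is nondecreasing and vanishes at $r=0$. Hence $f'\ge0$ and the density is log-convex, as observed for $\R^{m+1}$ in \cite[Appendix B]{JS}. Theorem \ref{thm:main} therefore contains the space form cases of both Alexandrov-type theorems.

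The inclusion is strict. Under the earlier hypotheses, once $\phi''$ is negative at some positive radius, it stays negative at all larger radii, whereas log-convexity imposes no such restriction. Moreover, as noted in \cite{JS}, the quantity \eqref{eq:compare} takes negative values for $\phi=-\sqrt{1+r^2}$ on $\R^{m+1}$ and for $\phi=-\log\cosh r$ on $\mathbb H^{m+1}$. Both densities are strictly log-convex.

\end{document}
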